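\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\eps{\varepsilon}
\def\O{\Omega}
\def\R{\mathbb{R}}
\def\HH{\mathcal{H}}
\def\G{\Gamma}
\def\one{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}

\title{Logarithmic spirals for a problem in optimal insulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the planar bodies of given area that cool most slowly when coated with a small amount $m$ of insulator, a question raised by Bucur, Buttazzo and Nitsch. No assumption is made on the topology or the regularity of the competitors. Every optimal body is a Jordan domain with an axis of symmetry, bounded by one smooth insulated arc and one analytic bare arc. Surprisingly, the two arcs wind infinitely many times around each of their common endpoints. They are asymptotic there to logarithmic spirals, whose winding rate is given by an explicit equation and behaves like $\pi^{-1}(3m/8)^{2/3}$.
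\end{abstract}

\section{Introduction}

This paper is about the best shape for a conducting body $\O\subset\R^2$ that has to be kept warm by a thin insulating film. If $h\ge0$ describes the thickness of the film along $\partial\O$, the temperature satisfies the Robin condition $h\,\partial_\nu u+u=0$ (see \cite{bcf,ab}), and the first eigenvalue of this problem is its decay rate. Minimizing the eigenvalue over all $h$ with $\int_{\partial\O}h=m$ gives
$$\lambda_m(\O)=\min_{u\in H^1(\O)}\frac{\int_\O|\nabla u|^2+\frac1m\big(\int_{\partial\O}|u|\big)^2}{\int_\O u^2}\;,\qquad h_{opt}=m\,\frac{|u|}{\int_{\partial\O}|u|}\;.$$
Bucur, Buttazzo and Nitsch \cite{bbn} discovered that on a disc $h_{opt}$ is nonconstant when $m$ is below a threshold $m_0$. They also showed that the disc is then not stationary for
\be\label{shape}
\min\big\{\lambda_m(\O)\ :\ |\O|\le\pi\big\}.
\ee
The problem has no solution in higher dimensions. The characterization of the optimal planar shape for small $m$ is the last of the open problems listed in \cite{bbn2}.

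The companion problem with a constant heat source is solved by the ball \cite{dnst}, and the stability of the ball for both problems is studied in \cite{hll}. Optimal shapes have been obtained in restricted classes, namely uniform domains \cite{dlw} and convex ones \cite{bkw}. The computations of \cite{bb} produce convex shapes with one axis of symmetry.

We will show that for small $m$ the solutions of \eqref{shape} look as follows.
\begin{itemize}
\item Every optimal body is a Jordan domain with an axis of symmetry. The insulator covers exactly one arc, and the boundary is smooth except at the two ends of that arc.
\item At both ends the boundary is asymptotic to a pair of logarithmic spirals. The blow-up limits there are not homogeneous and not unique: they are all the rotations of one explicit solution. In particular the optimal body is never convex.
\end{itemize}
The mechanism is simple to describe. With a suitable normalization, $|\nabla u|=1$ on the bare part of the boundary, while $\partial_\nu u=-c$ with $c>1$ on the insulated part. Thus $\log|\nabla u|$ jumps where the two parts meet. Its harmonic conjugate, which gives the direction of $\nabla u$, must then diverge logarithmically.

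Spiralling interfaces are known for nonvariational competition systems \cite{tvz}, and have been built as counterexamples in \cite{ak}. Here they are forced on every minimizer of an isotropic problem with constant coefficients.

Most of the work goes into regularity. In the thermal insulation problem of \cite{ck,kr} the temperature is bounded away from zero on its support, so that the boundary behaves like a minimal surface. In our case the surface energy degenerates where the insulator ends, and its linearization is cubic. Section \ref{sfree} develops a flatness theory for this situation. Section \ref{sarc} reduces the free boundary conditions to an ordinary differential equation and shows that there is a single insulated arc. Section \ref{sspiral} classifies the blow-ups. The last section lists what remains open.

\section{The shape optimization problem}\label{sshape}

We use the $SBV$ relaxation proposed in \cite{bbn}, after \cite{bg}; we refer to \cite{afp} for $SBV$ functions. For $u\in SBV(\R^2)$, $u\ge0$, set
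$$V(u)=|\{u>0\}|,\quad E(u)=\int|\nabla u|^2,\quad T(u)=\int_{J_u}(u^++u^-)\,d\HH^1,\quad N(u)=\int u^2,$$
and consider
\be\label{relax}
\lambda=\lambda(m)=\inf\Big\{\frac{E(u)+T(u)^2/m}{N(u)}\ :\ u\ne0,\ V(u)\le\pi\Big\}.
\ee
Nonnegative functions on Lipschitz domains, extended by zero, are admissible; so are holes and cracks. We multiply each solution by a constant so that $E(u)=\pi$, and we put
$$\O=\{u>0\},\qquad q=|\nabla u|,\qquad c=T(u)/m,\qquad\kappa=c^2-1.$$
Points are written $z=(x,y)=x+iy$. We denote by $\nu$ the outer normal, by $s$ the arclength, and by $H$ the curvature, which is positive for a disc.

\begin{teo}\label{main}
There exists $m_1>0$ such that for $0<m<m_1$ problem \eqref{relax} has a solution, and every solution has the following properties, where $o(1)\to0$ as $m\to0$.

\smallskip\noindent{\rm(i)} Up to a null set, $\O$ is a Jordan domain with an axis of symmetry, and $u$ is Lipschitz on $\overline\O$. The boundary consists of an open $C^\infty$ arc $\G_N$ and a closed arc $\G_D$, analytic except at its endpoints $P_1,P_2$. We have $-\Delta u=\lambda u$ in $\O$ and
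\be\label{bc}
\begin{cases}
u>0,\quad\partial_\nu u=-c,\quad 2cuH=\kappa+\lambda u^2-u_s^2&\hbox{on }\G_N,\\
u=0,\quad|\nabla u|=1&\hbox{on }\G_D\setminus\{P_1,P_2\}.
\end{cases}
\ee
{\rm(ii)} We have $\kappa=(1+o(1))(3m/8)^{2/3}$. The arc $\G_N$ has length $(4+o(1))\sqrt\kappa$, and $h_{opt}=u/c=\kappa-s^2/4+o(\kappa)$ on it, with $s$ measured from the midpoint.

\smallskip\noindent{\rm(iii)} Let $\theta_0=(1+o(1))\sqrt\kappa$ and $\beta=(1+o(1))\kappa/\pi$ be defined by
\be\label{pitch}
\beta=\frac{\log(c/\cos\theta_0)}{\pi-\theta_0}=\frac12\Big(\tan\theta_0-\frac{\kappa}{c^2}\cot\theta_0\Big).
\ee
Place the origin at $P_1$ or $P_2$. Up to a reflection, the limits of $u(r\,\cdot)/r$ as $r\to0$ are exactly the rotations of the function $u_*$ given by
\be\label{spiral}
u_*\Big(\frac{e^{-\pi\beta}}{1-i\beta}\,w^{1-i\beta}\Big)={\rm Im}\,w\qquad(\theta_0<\arg w<\pi)
\ee
and equal to zero elsewhere. Along both arcs $d\arg z/d\log|z|\to-\beta$ as $z\to0$. If $s$ is measured from the origin, then $sH\to-\beta$ on $\G_N$ and $sH\to\beta$ on $\G_D$.
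\end{teo}

The proof occupies Sections \ref{sshape}--\ref{sspiral}. The symbol $o(1)$ refers to an arbitrary sequence of solutions with $m\to0$, and to arbitrary choices of points and radii along it, so all estimates are uniform. Constants $C$ do not depend on $m$.

We write $\int_\G f(u,\nu)$ for the integral over $J_u$, summed over the sides on which the trace is positive; here $\nu$ points out of the side in question. Thus $T(u)=\int_\G u$, and
\be\label{chain}
Df(u)=f'(u)\nabla u\,dz-f(u)\,\nu\,d\G\qquad\hbox{if $f$ is Lipschitz and }f(0)=0.
\ee
Integrals restricted to a set $R$ are written $T(u;R)$, and so on. Let $j^2$ be the first Dirichlet eigenvalue of $B_1$, and $U$ the positive eigenfunction with $E(U)=\pi$. Then $|\nabla U|=1$ on $\partial B_1$, $N(U)=\pi/j^2$ and $\int U=2\pi/j^2$. Testing with $(U+m/2\pi)\one_{B_1}$ gives
\be\label{upper}
\lambda\le j^2\,\frac{\pi+m}{\pi+2m}\;.
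\ee
By dilation, $\Phi(w):=V(w)E(w)/\pi+T(w)^2/m\ge\lambda N(w)$ for every $w\ge0$. The first step is a standard concentration-compactness argument.

\begin{prop}\label{exist}
If $m<4\pi/j^2$, problem \eqref{relax} has a solution, and all solutions have $V(u)=\pi$. As $m\to0$, after translations, $\lambda\to j^2$, $u\to U$ and $\nabla u\to\nabla U$ in $L^2$.
\end{prop}

\begin{proof}
We use $4\pi N(w)\le|Dw|(\R^2)^2$. This inequality and \eqref{upper} exclude $E=0$ for a solution, and hence, by dilation, $V<\pi$.

Take $u_n$ with $V=\pi$, $N=1$ and $\Phi(u_n)-\lambda\to0$, where $m$ is either fixed or tends to $0$. We have $\|(u_n-M)^+\|_2\le(\sqrt{E(u_n)}/M+T(u_n))/\sqrt{4\pi}$, which stays away from $1$ for large $M$. So $\int u_n^{3/2}$ stays away from $0$. By H\"older's and Sobolev's inequalities on unit squares $Q$, this integral is at most $C\sup_Q\|u_n\|_{L^1(Q)}^{1/2}$. After translations, therefore, $u_n\to u\ne0$ in $L^1_{loc}$.

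The $SBV$ compactness theorem, applied to $(u_n\wedge M-\delta)^+$, gives $u\in SBV$ and the lower semicontinuity of $E$. That of $T$ follows from \cite[Theorem 5.22]{afp}, since $a+b=\sup\{\varphi(a)-\varphi(b):\varphi\in C^1,\ |\varphi(t)|\le t\}$ for $a\ne b$.

Let $M_n,R_n\to\infty$ slowly. Let $\chi_n$ be a cutoff between $B_{R_n}$ and $B_{2R_n}$, the radii being chosen so that the integral of $u_n^2+\one_{\{u_n>0\}}$ over this annulus tends to $0$. Split $u_n$ into
$$u_n^1=\chi_n(u_n\wedge M_n),\qquad u_n^2=\chi_n(u_n-M_n)^+,\qquad u_n^3=(1-\chi_n)u_n.$$
Then $u_n^1\to u$ in $L^2$, and $V,N$ are additive up to $o(1)$. Moreover $\sum E(u_n^i)\le E(u_n)+o(1)$ and $\sum T(u_n^i)\le T(u_n)$. Consequently
$$\sum_i\big(\Phi(u_n^i)-\lambda N(u_n^i)\big)+\frac1\pi V(u_n^1)\big(E(u_n^2)+E(u_n^3)\big)\to0,$$
and every term is nonnegative. For fixed $m$ we obtain $\Phi(u)\le\lambda N(u)$, so a dilation of $u$ is a solution. If $m\to0$, then $T(u_n)\to0$, and hence $N(u_n^2)+N(u_n^3)\to0$. Thus $u\in H^1$, $N(u)=1$, $V(u)\le\pi$ and $E(u)\le\liminf E(u_n)\le j^2$. The Faber--Krahn inequality and its equality case conclude the proof.
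\end{proof}

Given a competitor $w$, write $[E]=E(w)-E(u)$, and similarly for $V,T,N$. The inequality $\Phi(w)\ge\lambda N(w)$ becomes
\be\label{min}
[E]+[V]+2c[T]+\frac1\pi[V][E]+\frac1m[T]^2\ge\lambda[N].
\ee
Since $[T]\ge-cm$, we have $2c[T]+[T]^2/m\le c[T]$ whenever $[T]\le0$.

\medskip\noindent{\it A symmetrization estimate.} Let $\O_t=\{u>t\}$, $|\O_t|=\pi r(t)^2$ and $d(t)=P(\O_t)-2\pi r(t)\ge0$. Let $L(t)=\HH^1(\{u^-\le t<u^+\})$, so that $\int L\,dt=cm-2\int_{J_u}u^-$. Let $u^*$ be the Schwarz rearrangement of $u$, and let $u^\sharp\in H^1_0(B_1)$ solve $-\Delta u^\sharp=\lambda u^*$. On the circle of radius $r(t)$,
$$|\nabla u^\sharp|=\gamma(t):=\frac\lambda{2\pi r(t)}\int_{\O_t}u\le C.$$
Transport $|\nabla u^\sharp|$ to a function $\bar q$ on $\O$, by a measure preserving map that carries $u^*$ to $u$. Then $\bar q=\gamma(u)$ a.e.\ on $\{q>0\}$. The coarea formula gives
$$\int_\O q\bar q=\lambda N+\int\gamma\,(d-L)\,dt,\qquad\hbox{while}\qquad\int_\O\bar q^2\le\lambda^2N/j^2.$$
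Using $\lambda N=\pi+c^2m$ and \eqref{upper}, we find
\be\label{deficit}
\int_\O(q-\bar q)^2+2\int\gamma d\,dt\le2\int\gamma L\,dt-c^2m-(1-o(1))m.
\ee
In particular $1/C\le c\le C$.

\medskip\noindent{\it An upper bound.} Suppose that $W=\R^2$, or that $W$ is the exterior of a disc near whose boundary $u<k_0$. Suppose also that $|W\cap\O_{k_0}|=o(1)$. For $k\ge k_0$ put $w=(u-k)^+\one_W$. The variation $u+tw$ in \eqref{min} gives $E(w)+cT(w)=\lambda\int uw$. Hence
$$\|w\|_2\le V(w)+E(w)+T(w)\le V(w)+o(1)\|w\|_2.$$
So $\phi(k)=\int w$ satisfies $\phi\le C(-\phi')^{3/2}$, and
\be\label{sup}
\sup_Wu\le k_0+o(1).
\ee
In particular $u\le C$.

We call a point {\it interior} if $u$ is a positive smooth solution of $-\Delta u=\lambda u$ near it, and {\it exterior} if $u=0$ near it. The remaining points form a closed set $K$. The next lemma adapts the argument of \cite{dcl}.

\begin{lem}\label{interior}
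For $0<a\le1$ set $G(z,r)=\int_{B_r(z)}q^2+\int_{\G\cap B_r(z)}u\wedge a$. There is $\eps_0>0$ with the following property for small $m$. If $G(z,r)+r^2\le\eps_0ar$ and the mean of $u\wedge a$ on $B_r(z)$ is at least $a/2$, then all points of $B_{r/2}(z)$ are interior.
\end{lem}

\begin{proof}
We claim that, for suitable $\vartheta$ and $\eps$, we have $G(z,\vartheta r)\le\vartheta^{3/2}G(z,r)$ whenever $r^2/\eps\le G(z,r)\le\eps ar$ and the mean is at least $a/4$.

Fix a small $\vartheta$ and rescale a sequence of counterexamples as $u_k=u(z+r\,\cdot)/r$. Then $G_k\to\infty$ and $G_k=o(a_k)$, and $(u_k\wedge a_k)/a_k$ tends to a constant $\ge1/4$. The jump set of $\max(u_k,a_k/8)$ has length $o(1)$. By the compactness theorem of \cite{dcl} (see \cite[Proposition 7.5]{afp}), for suitable constants $b_k$ the functions $(\max(u_k,a_k/8)-b_k)/\sqrt{G_k}$ converge a.e.\ to some $v\in H^1(B_1)$, and the Dirichlet integral is lower semicontinuous.

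For a.e.\ $\sigma$, along a subsequence, the energy on $\partial B_\sigma$ is $O(G_k)$. On that circle $u_k$ therefore exceeds $a_k/8$ and has no jump, and the convergence to $v$ holds in $H^{1/2}$. Comparing with the harmonic extension $w_k$ in \eqref{min} gives
$$E(u_k;B_\sigma)+cT(u_k;B_\sigma)\le(1+o(1))E(w_k;B_\sigma)+C.$$
So $v$ is harmonic and $G_k(0,\vartheta)/G_k\to\int_{B_\vartheta}|\nabla v|^2\le C\vartheta^2$. This proves the claim.

By Poincar\'e's inequality, the mean of $u\wedge a$ changes by at most $C(G+r^2)/r$ from one scale to the next. We can thus iterate at every $z'\in B_{r/2}(z)$. We find $G(z',\sigma)\le C\eps_0ar(\sigma/r)^{3/2}$, and all the means stay above $a/4$. Hence $u$ has no jumps and $u\ge a/4$ in $B_{r/2}(z)$. The equation follows from \eqref{min}.
\end{proof}

For a unit vector $e$ we define the {\it excess}
$$X_e(u;R)=\int_{\O\cap R}|\nabla u-e|^2+\int_{\G\cap R}u\,|\nu+e|^2=(E+V+2T)(u;R)-2\,e\cdot Du(R),$$
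and we set $X(z,r)=\min_eX_e(u;B_r(z))$.

\begin{prop}\label{global}
As $m\to0$ we have $c\to1$, $u\to U$ in $C^\infty_{loc}(B_1)$, and $u=o(1)$ on $\{|z|\ge1-o(1)\}$. Moreover
\be\label{coarse}
X(z,r)\le o(1)(m+r^2)\qquad\hbox{for }z\in K,\ r=o(1).
\ee
\end{prop}

\begin{proof}
Proposition \ref{exist} and Lemma \ref{interior} give the smooth convergence, and \eqref{sup} then gives the bound on $u$. So $L(t)$ vanishes except at levels $t=o(1)$. At such levels $\gamma$ and $\bar q$ equal $1+o(1)$. Now \eqref{deficit} becomes
$$\int_\O(q-\bar q)^2+2\int\gamma d\,dt+4\int_{J_u}u^-+(c-1)^2m=o(m),$$
and in particular $c\to1$. With $B=B_r(z)$ and $e=-z/|z|$, the coarea formula gives
$$X_e(u;B)=\int_{\O\cap B}(q-1)^2+4\int_{J_u\cap B}u^-+\int_0^{o(1)}\!\int_{\partial^*\O_t\cap B}|\nu+e|^2\,d\HH^1dt.$$
The first two terms are $o(m+r^2)$. For the third we use the theorem of Fusco and Julin \cite{fj}. Since $r(t)$ is close to $1$, it provides a point $z_t$ with
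$$|\O_t\triangle B_{r(t)}(z_t)|^2+\int_{\partial^*\O_t}\Big|\nu-\frac{\zeta-z_t}{|\zeta-z_t|}\Big|^2d\HH^1(\zeta)\le Cd(t).$$
As $|\O_t\triangle B_1|=o(1)$, we have $\min(|z_t|^2,1)\le C\min(d(t),1)+o(1)$. The inner integral in the third term is thus at most $Cd(t)+o(1)P(\O_t;B)$. We integrate in $t$ and use $|Du|(B)\le C(m+r^2)$.
\end{proof}

\section{The free boundary}\label{sfree}

In this section $u_k=u(z_k+r_k\,\cdot)/r_k$, followed by a rotation, denotes a sequence of rescalings with $z_k\in K$, $r_k\to0$ and $m\to0$. We put $e_2=(0,1)$, and pass to subsequences freely.

\begin{lem}\label{clear}
Let $Z_t=\{z:u(z)>0,\ u(z)+|z-z_0|<t\}$ and $F(t)=\int_{Z_t}u(q+1)$. If $r^2\le m$ and $F(r)/r^3$ is smaller than a universal constant, then $|Z_{r/2}|=0$.
\end{lem}

\begin{proof}
Let $\sigma(t)$ be the integral of $u$ over $\partial^*\{u+|z-z_0|<t\}\setminus J_u$. By coarea, $F'\ge\sigma$ a.e. If $\sigma(t)\le m$, then \eqref{min} with $w=u\one_{Z_t^c}$ gives
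$$\int_{Z_t}(q^2+1)+\int_\G u\,\one_{\{u+|z-z_0|<t\}}\le C\sigma(t).$$
The Sobolev inequality then yields $\|u\one_{Z_t}\|_2\le C\sigma$, and so $F\le C\sigma^{3/2}$. If $\sigma(t)>m$, the last inequality holds because $F\le r^3$. Hence $(F^{1/3})'\ge1/C$ wherever $F>0$.
\end{proof}

\begin{lem}\label{limits}
Suppose that, locally in $B_R$ with $R\le\infty$, $X_{e_2}(u_k)\to0$ and $T(u_k)$ is bounded. Then for some $a\ge0$ we have in $B_R$
$$u_k\to(a+y)\one_{\{y>0\}}\ \hbox{ in }L^1_{loc},\qquad u_k\,d\G\rightharpoonup a\,\HH^1|_{\{y=0\}}.$$
Compact subsets of $\{y<0\}$ are eventually exterior. Compact subsets of $\{y>0\}$ are eventually interior, and the convergence on them is $C^1$.
\end{lem}

\begin{proof}
The measures $Du_k$ are locally bounded. So are the means of $u_k$, since otherwise Lemma \ref{interior} would make the origin interior. By \eqref{chain} and the Cauchy--Schwarz inequality, for Lipschitz $f$ with $f(0)=0$,
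$$Df(u_k)-e_2\big(f'(u_k)\one_{\{u_k>0\}}dz+f(u_k)\,d\G\big)\to0\quad\hbox{locally in total variation}.$$
Taking $f(t)=t$, we see that the limit is a nondecreasing function $\phi(y)$. We also see that the area of $\{u_k>0\}$ and the measure $u_k\,d\G$ tend to zero in the interior of $\{\phi=0\}$. Near a point where $\phi>0$, take $f$ nondecreasing, comparable to $t$, and constant on the local range of $\phi$. This shows that $u_k\,d\G\to0$ there, and then $\phi'=1$. So $\phi$ is either $0$ or $(a+y-y_0)\one_{\{y>y_0\}}$, and Lemma \ref{interior} applies where $\phi>0$.

It remains to show that compact sets in the interior of $\{\phi=0\}$ are eventually exterior; then $y_0=0$, because $z_k\in K$. If $r_k=O(\sqrt m)$, this follows from Lemma \ref{clear}. If $r_k/\sqrt m\to\infty$, we claim that
$$\int_{B_r(z)}u\ge r^3/3\qquad\hbox{for }z\in K,\ \sqrt m\le r=o(1).$$
By \eqref{coarse} and the previous case, this holds while $r=O(\sqrt m)$, since $\int_{B_1}y^+=2/3$. At the first radius where equality occurs, the rescalings would tend to $(y-y_0)^+$. The inequality at smaller radii forces $y_0\le0$, so the limit has integral at least $2/3$ on $B_1$, a contradiction. The claim excludes points of $K$ from the compact sets in question, and these sets cannot be interior.
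\end{proof}

At scale $\sqrt m$ the lemma applies in the whole plane, by \eqref{coarse}. There $a=0$, since the total mass of $u_k\,d\G$ is $c$. We can therefore choose $r_m=o(\sqrt m)$ so that
\be\label{rm}
X(z,r)+T(u;B_r(z))=o(1)\,r^2\qquad\hbox{for }z\in K,\ r_m\le r=o(1).
\ee
Below the scale $r_m$ the nonlocal terms in \eqref{min} are negligible. Let $z\in K$, $r\le r_m$, and let $w=u$ outside a compact set $R\subset B_r(z)$. Then, for every $e$,
\be\label{almost}
X_e(u;R)\le X_e(w;R)+o(1)\big(X_e(u;R)+r^2\big).
\ee
Indeed, we may assume $[X_e]\le0$, and we have $[X_e]=[E]+[V]+2[T]$. So $[E],[V],[T]$ are all $O(X_e(u;R)+r^2)=o(m)$. Now use \eqref{min}, together with $c\to1$ and $u=o(1)$ on $R$.

\medskip\noindent{\it A competitor.} The next two lemmas share a construction. Assume that $X_{e_2}(u_k;B_1)\le M_k$ and $r_k=o(\sqrt{M_k})$. Assume also that compact subsets of $B_1\cap\{y>0\}$ are eventually interior, and those of $B_1\cap\{y<0\}$ exterior. For suitable constants $b_k$,
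$$v_k=(u_k-y-b_k)/\sqrt{M_k}\to v\quad\hbox{in }C^1_{loc}(B_1\cap\{y>0\}),$$
where $v$ is harmonic and $\int|\nabla v|^2\le1$. For $|x|<1/2$ consider the slice $\phi=u_k(x,\cdot)$ on $(-1/2,1/2)$, and put
$$Y_k(x)=\int_{\{\phi>0\}}|\phi'-1|^2\,dy+\sum_{\rm jumps}\phi(y-),\qquad\hbox{so that}\qquad\int Y_k\,dx\le M_k.$$
Suppose that $Y_k(x)\le\sigma_k$, where $\sigma_k$ is a threshold to be chosen below the values of $u_k$ on compact subsets of $\{y>0\}$. Define $y_k(x)=\sup\{y:\phi(y-)\le\sigma_k\}$, which tends to $0$. Above $y_k(x)$, the slice is positive and has no jumps. Its negative variation is at most $\sigma_k$, so below $y_k(x)$ its positive variation is at most $2\sigma_k$. Using $1\le|\phi'-1|^2+2\phi'$, we get
\be\label{below}
\phi\le2\sigma_k\ \hbox{ below }y_k(x),\qquad\int_{-1/2}^{y_k(x)}\phi\,dy\le10\sigma_k^2.
\ee

By Fatou's lemma, for a.e.\ $x_1<x_2$ we have $Y_k(x_i)\le CM_k$ along a subsequence. Let $R=(x_1,x_2)\times(-1/2,1/2)$ and $R^+=R\cap\{y>0\}$. Let $\Sigma_k$ be the segment joining the two points $(x_i,y_k(x_i))$. Let $\tilde v$ minimize the Dirichlet integral on $R^+$ among functions equal to $v$ on the three upper sides.

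Extend $v_k$ from the part of $\partial R$ above $\Sigma_k$ to a bounded sequence in $H^1(\partial R)$. The harmonic extensions converge strongly in $H^1(R)$, to $\hat v$ say. Adding to them the even reflection of $\tilde v-\hat v$, we obtain uniformly bounded functions $\tilde v_k$. Our competitor $w_k$ equals $(y+b_k+\sqrt{M_k}\,\tilde v_k)^+$ in $R$ above $\Sigma_k$, and $0$ below. Its excess on $\overline R$ has three parts:
\begin{itemize}
\item a bulk part, at most $M_k\big(\int_{R^+}|\nabla\tilde v|^2+o(1)\big)$;
\item a part on $\Sigma_k$;
\item a part on the lateral sides, controlled by \eqref{below}.
\end{itemize}

We first treat the case where the jump is large compared with the radius.

\begin{lem}\label{thick}
There are $\eps_1,\vartheta\in(0,1)$ with the following property for small $m$. Let $z\in K$, $r\le r_m$ and $a\le1$. Suppose that $u\notin(0,a)$ a.e.\ in $B_r(z)$, and that $X(z,r)+r^2\le\eps_1ar$. Then
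$$X(z,\vartheta r)+(\vartheta r)^2\le\vartheta^{3/2}\big(X(z,r)+r^2\big),\qquad P(\O;B_r(z))\ge r.$$
Moreover, in $B_{r/2}(z)$ the strip $|e\cdot(\zeta-z)|\le r/100$, for the optimal $e$, has only interior points on one side and only exterior points on the other.
\end{lem}

\begin{proof}
Rescale a sequence of counterexamples, and put $M_k=X_{e_2}(u_k;B_1)+1=o(a_k)$. Then $\int_\G|\nu+e_2|^2\to0$. Since $D\one_{\{u_k>0\}}=-\nu\,d\G$, the sets $\{u_k>0\}$ converge to a half-plane $\{y>y_0\}$, which may contain or miss $B_1$. The measures $d\G$ converge to length on its boundary.

Above the line, Lemma \ref{interior} applies. Below it, every point is surrounded by a circle on which $u_k=0$, and $u_k$ vanishes inside this circle by \eqref{min}. So $y_0=0$, and only the decay estimate remains.

Take $\sigma_k=a_k/3$; then the slices vanish below $y_k$. Let $e'\to e_2$ be the normal to $\Sigma_k$. The excess of $w_k$ with respect to $e'$ has only the bulk part, so \eqref{almost} gives
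$$\int_{R^+}|\nabla v|^2\le\limsup X_{e'}(u_k;R)/M_k\le\int_{R^+}|\nabla\tilde v|^2.$$
Thus $v=\tilde v$ extends harmonically by even reflection. It follows that $X_{e'}(u_k;B_\vartheta)\le(C\vartheta^2+o(1))M_k$, a contradiction for small $\vartheta$.
\end{proof}

The degenerate case is the main step. It rests on a dichotomy: either the jump is visible at the centre, at the much smaller scale $\eps r$, or it is negligible in the whole disc.

\begin{lem}\label{thin}
There are $\eta,\vartheta\in(0,1)$ with the following property, for every small $\eps$ and all $m$ small enough depending on $\eps$. If $z\in K$, $r\le r_m$ and
$$X(z,r)\le\eps^3r^2,\qquad T(u;B_r(z))\le r^2,\qquad T(u;B_{\eps r}(z))\le\eta(\eps r)^2,$$
then $X(z,\vartheta r)\le\eps^3(\vartheta r)^2$.
\end{lem}

\begin{proof}
Fix a small $\vartheta$ and take counterexamples with $\eta\to0$ and $\eps\to0$. We may take $m$ so small that $r_m$ and the factor $o(1)$ in \eqref{almost} are $o(\eps^3)$. Lemma \ref{limits} applies at the scale $r$. It also applies at the scale $\eps r$, where the limit is $y^+$. We use the construction above with $M_k=\eps^3$ and $\sigma_k=\eps^2$.

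Call $x$ admissible if $Y_k(x)\le\eps^2$. The other $x$ have measure at most $\eps$. On an admissible slice,
$$u_k=y+b_k+o(\eps)\qquad\hbox{above }y_k(x).$$
This follows from the $C^1$ convergence for $y>\delta$, and from the Cauchy--Schwarz inequality, which gives an error $C\eps\sqrt\delta$, for $y<\delta$. There is an admissible $x$ with $|x|<2\eps/3$. On that slice, the convergence at scale $\eps$ shows that $y_k(x)=o(\eps)$ and $b_k=o(\eps)$. In particular $u_k\to y^+$, and $T(u_k)\to0$ locally.

Put $g_k=y_k/\eps\ge-o(1)$ and $\Psi_\tau(g)=\int_0^\tau\max(g,t)\,dt$. On an admissible slice,
$$\int_{-1/2}^{1/2}(u_k\wedge\tau\eps)\,dy=\tau\eps/2-\eps^2\Psi_\tau(g_k(x))+o(\eps^2).$$
Consider the rectangle between two admissible slices $x,x'$. Let $\eps^3S_k\le\eps^3$ be the part of the excess in it that is carried by $\G$ and by $\{u_k<\tau\eps\}$. By \eqref{chain}, the area of $\{0<u_k<\tau\eps\}$ in the rectangle, plus $\int_\G u_k\wedge\tau\eps$, is at most $\eps^3+2\tau\eps|x-x'|$. Estimating $|D_x(u_k\wedge\tau\eps)|$ by the Cauchy--Schwarz inequality, we obtain
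\be\label{holder}
\big|\Psi_\tau(g_k(x))-\Psi_\tau(g_k(x'))\big|\le\big(2\tau|x-x'|S_k\big)^{1/2}+o(1).
\ee
Hence $g_k$ converges, uniformly on admissible points, to a continuous $g\ge0$ with $g(0)=0$.

We now use the competitor. The lateral part of its excess is $O(\eps^4)$. On $\Sigma_k$ we have $w_k\le\eps(\max_ig(x_i)+o(1))$. So \eqref{almost} yields
\be\label{compare}
\limsup\eps^{-3}X_{e_2}(u_k;R)\le\int_{R^+}|\nabla\tilde v|^2+\Xi,\qquad\Xi=\max_ig(x_i)\,\frac{(g(x_1)-g(x_2))^2}{x_2-x_1}\;.
\ee
The excess in the region $\{y>\delta\}$, as $\delta\to0$, already accounts for $\int_{R^+}|\nabla v|^2\ge\int_{R^+}|\nabla\tilde v|^2$. Therefore $\limsup S_k\le\Xi$ for $x,x'\in(x_1,x_2)$. Taking $\tau=g(x)$ in \eqref{holder}, and using continuity, we get
\be\label{harnack}
g(x)^3\le8|x-x'|\,\Xi(x_1,x_2)\qquad\hbox{whenever }x,x'\in[x_1,x_2]\hbox{ and }g(x')=0.
\ee

This forces $g\equiv0$. Otherwise, up to a reflection, there is a zero $x'\ge0$ of $g$, with points $x_2\downarrow x'$ where $g(x_2)>0$. If $g(x_1)=g(x_2)$ for some $x_1\in[-1/4,x']$, then $\Xi=0$. If not, then $g(-1/4)<g(x_2)$, and $\Xi(-1/4,x_2)\le4g(x_2)^3$. In both cases \eqref{harnack} with $x=x_2$ gives $1\le32(x_2-x')$, which is absurd.

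So $\Xi=0$, and \eqref{compare} has three consequences. First, $v=\tilde v$ is harmonic after even reflection. Second, $\one_{\{u_k>0\}}\nabla v_k\to\one_{\{y>0\}}\nabla v$ strongly in $L^2(R)$. Third, the jump part of the excess is $o(\eps^3)$. Let $e'$ be the direction of $e_2+\eps^{3/2}\nabla v(0)$, and note that $\partial_yv(0)=0$. Since $T(u_k;B_\vartheta)\to0$, we find $X_{e'}(u_k;B_\vartheta)\le(C\vartheta^4+o(1))\eps^3$, a contradiction.
\end{proof}

With this $\eta$ define, for $z\in K$,
$$\rho(z)=\sup\big\{0\le r\le r_m\ :\ T(u;B_r(z))\ge\eta r^2\big\},\qquad\G_N=\{\rho>0\},\qquad\G_D=\{\rho=0\}.$$
From now on $\O$ denotes the set of interior points.

\begin{prop}\label{jordan}
For small $m$, the set $K=\partial\O$ is a Jordan curve, which is Reifenberg flat with constant $o(1)$ at all scales $o(1)$. The function $u$ is Lipschitz on $\overline\O$, and $q=1+o(1)$ where $u=o(1)$. The set $\G_N=K\cap\{u>0\}$ is nonempty and open in $K$. It is of class $C^{1,1/4}$, uniformly at the scale $u(z)$, and $\partial_\nu u=-c$ on it.
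\end{prop}

\begin{proof}
Start from \eqref{rm} and iterate Lemma \ref{thin} as long as $\eps r>\rho(z)$. At the last radius we have $X\le\eps^3r^2\le\eps\rho(z)^2$. Since $\eps$ is arbitrary, $X(z,r)=o(1)r^2$ for $\rho(z)\le r=o(1)$. By Lemma \ref{limits}, all rescalings with $r_k\ge\rho(z_k)$ converge in the whole plane:
\be\label{blow}
u_k\to(a+y)\one_{\{y>0\}},\qquad a=\frac\eta2\lim\frac{\rho(z_k)}{r_k}\;.
\ee

Let $\rho=\rho(z)>0$. By \eqref{blow} and Lemma \ref{clear}, with $a=\eta\rho/8$ we have $u\notin(0,a)$ in $B_a(z)$. Let $r_0$ be a small fixed multiple of $a$. We can iterate Lemma \ref{thick} from the radius $r_0$ at all points of $K\cap B_{a/2}(z)$, and we get $X\le Car(r/r_0)^{1/2}$ at radius $r$. Together with the lower bound on the perimeter, this shows that the optimal directions at consecutive scales, or at points at distance $r$, differ by at most $C(r/r_0)^{1/4}$. So near $z$ the set $K$ is a $C^{1,1/4}$ graph, with $\O$ on one side and exterior points on the other.

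The Neumann condition follows from \eqref{min}. By Schauder estimates, the convergence in \eqref{blow} is $C^1$ up to the boundary when $a>0$. In particular $u(z)\simeq\rho(z)$, and $\G_N$ is open. The flatness of $K$ follows from this, and from \eqref{blow} at larger scales.

Let $z'\in\O$ be close to $K$, and let $z\in K$ be a nearest point. Apply \eqref{blow} with radius $\max(|z'-z|,\rho(z))$. This gives $q(z')=1+o(1)$ and $u(z')\simeq|z'-z|+\rho(z)$. Since $\rho(z)\le C\,{\rm dist}(z,\G_D)$, the function $u$ vanishes continuously on $\G_D$. As $T(u)>0$, the set $\G_N$ is nonempty.

Finally, $\O$ fills about half of each small disc centred on $K$, so $K$ tends to $\partial B_1$ in the Hausdorff distance. By Reifenberg's topological disc theorem \cite{re}, $K$ is a single Jordan curve. The domain $\O$ is then nontangentially accessible \cite{kt}, so the gradient bound makes $u$ Lipschitz.
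\end{proof}

\section{The insulated arc}\label{sarc}

We first obtain the free boundary conditions by means of an Airy stress function; see \cite{ly} for a related use with Robin conditions. Inner variations in \eqref{min} show that the matrix-valued measure
$$\big((q^2+1-\lambda u^2)I-2\nabla u\otimes\nabla u\big)\one_\O\,dz+2cu\,(I-\nu\otimes\nu)\,\HH^1|_{\G_N}$$
is divergence free in $\R^2$. Its cofactor is therefore a Hessian. So there is a continuous function $\psi$, vanishing outside $\O$, with
\be\label{airy}
D^2\psi=\nabla u\otimes\nabla u+\tfrac12(1-\lambda u^2-q^2)I\ \hbox{ in }\O,\qquad\nabla\psi=-cu\nu\ \hbox{ on }\G_N.
\ee
Here $\nabla\psi$ is Lipschitz on $\overline\O$. It vanishes at every $z\in\G_D$, because $|D^2\psi|(B_r(z))\le Cr^2$ and $\psi=0$ on a fixed portion of $B_r(z)$.

The function $\psi$ has one more derivative than $u$, and $\G_N$ is a regular level set of $\psi$. Combining this with Schauder estimates for the Neumann problem, we see that $\G_N$ is $C^\infty$, uniformly at the scale $u$. In particular $u|D^2u|\le C$ in $\O$. The identity $\psi_{\tau\tau}=H\psi_\nu$, with $\tau$ the tangent, gives the curvature equation in \eqref{bc}.

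On $\G_N$ we have $u_{\nu\nu}=-\lambda u-u_{ss}+cH$ and $u_{\tau\nu}=-Hu_s$. With $p=\log q$ and $\theta=\arctan(u_s/c)$, this gives
\be\label{pnu}
\partial_\nu p=\theta_s-H+c\lambda u/q^2.
\ee
Set
$$\delta^2=|\kappa|+\sup_{\G_N}(u_s^2+u)=o(1).$$
Since $\log|\nabla U|=U+O(U^2)$ near $\partial B_1$, we can choose $t\to0$ so slowly that $\delta=o(t)$ and $|p-u|\le Ct^2$ on $\{u=t\}$. In the layer $\O\cap\{u<t\}$, the function $\Delta p=-\lambda\,{\rm div}(u\nabla u/q^2)$ is bounded. In this layer we write
$$p=u+p_0+p_1,$$
where $p_1=0$ on $K$, and $p_0$ is bounded, harmonic and zero on $\{u=t\}$. The barrier $2tu-u^2$ gives $|p_1|\le Ctu$. Hence $|\nabla p_1|\le Ct$ on $\G_N$.

\begin{lem}\label{bern}
The function $p_0$ has nontangential limit $0$ at almost every point of $\G_D$ with respect to harmonic measure. Consequently $|p_0|\le C\delta^2$.
\end{lem}

\begin{proof}
In a nontangentially accessible domain, a bounded harmonic function has nontangential limits a.e., and it is the integral of these limits against harmonic measure \cite{jk}. Let $q\to q_0$ nontangentially at $z\in\G_D$, and blow up at $z$, keeping $m$ fixed. The limit of $u$ is harmonic with gradient of constant length, so it equals $q_0y$ in suitable coordinates. By \eqref{airy}, the limit of $\psi$ is
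$$\tfrac14\big((1+q_0^2)y^2+(1-q_0^2)x^2\big).$$
It vanishes on the limit boundary, so $q_0\ge1$. If $q_0>1$, every blow-up of $u$ is positive on its boundary except at the origin, so $z$ is isolated in $\G_D$. There are only countably many such points. Finally, on $\G_N$ we have $p_0=\frac12\log(1+\kappa+u_s^2)-u=O(\delta^2)$.
\end{proof}

By \eqref{bc} and \eqref{pnu}, on $\G_N$ we have
\be\label{preode}
\theta_s=\frac{\kappa-u_s^2}{2cu}-1+o(1)+\partial_\nu p_0.
\ee
We show that the last term is negligible. For $z\in\G_N$ put $\ell=u(z)/\delta\le\delta$. Within arclength $\ell/2$ of $z$, the function $u$ is comparable to $u(z)$ and $|H|\le C\delta/\ell$. By flatness, $K\cap B_{\ell/4}(z)$ is just a piece of this almost straight arc. Define
$$S^2=\sup_{z\in\G_N}\ \ell\int_{\G_N\cap B_{\ell/20}(z)}\theta_s^2\,ds,$$
which is finite because $|\theta_s|\le C/u$. On $\G_N$ we have $\partial_sp_0=\theta_s\tan\theta-u_s$. The Rellich identity, localized by a cutoff, gives
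$$\ell\int_{\G_N\cap B_{\ell/20}}|\partial_\nu p_0|^2\le C\ell\int_{\G_N\cap B_{\ell/10}}|\partial_sp_0|^2+C\|p_0\|_\infty^2\le C\delta^2S^2+C\delta^4.$$
Inserting this in \eqref{preode} yields $S\le C\delta+C\delta S$. Hence
\be\label{S}
S\le C\delta,\qquad\ell\int_{\G_N\cap B_{\ell/20}}|\partial_\nu p_0|^2\le C\delta^4.
\ee

\begin{prop}\label{arc}
For small $m$, the set $\G_N$ is a single arc with two distinct endpoints, and part {\rm(ii)} of Theorem \ref{main} holds. Moreover $|u_s|=(1+o(1))\sqrt\kappa$ at the points of $\G_N$ where $u=o(\kappa)$.
\end{prop}

\begin{proof}
Take any points $z=z(s_0)\in\G_N$, and consider the $1$-Lipschitz functions $\sigma\mapsto u(s_0+\ell\sigma)/u(z)$. By \eqref{preode} and \eqref{S}, they converge to a {\it profile} $g$ with $g(0)=1$. The convergence is $C^1_{loc}$ on the maximal interval around $0$ where $g>0$, and there
\be\label{ode}
g''=\frac{\bar\kappa-g'^2}{2g}-\omega,\qquad\bar\kappa=\lim\frac\kappa{\delta^2}\;,\qquad\omega=\lim\frac{u(z)}{\delta^2}\;.
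\ee
The quantity $I=g(g'^2-\bar\kappa+\omega g)$ is constant, and $g''=-\omega/2-I/(2g^2)$. If $I>0$, then $g$ is strictly concave and reaches zero with infinite slope, which is impossible. So $I\le0$. At $\sigma=0$ this says that
$$u_s^2+u\le\kappa+o(\delta^2)\qquad\hbox{on }\G_N.$$
Therefore $\kappa>0$ and $\kappa\le\delta^2\le(2+o(1))\kappa$. From now on we rescale with $\sqrt\kappa$ in place of $\delta$, so that $\bar\kappa=1$. There are three kinds of profile.
\begin{itemize}
\item[(a)] $\omega>0$ and $I<0$. Then $g$ is positive on $\R$, and is periodic or constant.
\item[(b)] $\omega>0$ and $I=0$. Then $g$ is a parabola, and $u=\kappa-(s-s_1)^2/4+o(\kappa)$ for $|s-s_1|<(2-o(1))\sqrt\kappa$. We call this part of $\G_N$ a {\it hump}.
\item[(c)] $\omega=0$. Then $g'^2=1+I/g$. If $I<0$, the profile is strictly convex and tends to $\infty$ in both directions. If $I=0$, it is affine with slope $\pm1$.
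\end{itemize}

We select among these by a second variation. Extend $u$ smoothly across a compact part of $\G_N$, and move the boundary by $t\varphi\nu$. The first variation of $E+V+2cT-\lambda N$ has density $q^2+1-\lambda u^2+2c(u_\nu+Hu)$, which vanishes. We differentiate it using $\dot\nu=-\varphi_s\tau$, $\dot H=-\varphi_{ss}-H^2\varphi$ and the identities that precede \eqref{pnu}. Then \eqref{min} gives
$$\int_{\G_N}\Big(cu\varphi_s^2-(Hq^2+cuH^2-c\lambda u)\varphi^2\Big)ds+\frac1\pi\dot V\dot E+\frac1m\dot T^2\ge0.$$
For a fixed test function $\varphi$ in the variable $\sigma$, we have $\dot V\dot E=O(\kappa)$. The integral, divided by $\sqrt\kappa$, tends to
$$Q(\varphi)=\int\big(g\varphi'^2-(g''+\omega)\varphi^2\big)\,d\sigma.$$
Hence there cannot be two test functions with disjoint supports and $Q<0$, on one profile or on two: a combination of them would have $\dot T=0$.

This excludes (a). For constant $g$ the form is negative on every long interval. For periodic $g$ the Jacobi equation $(g\varphi')'+(g''+\omega)\varphi=0$ has the oscillating solution $g'$, so the same is true. In case (b) we have $Q=\int(g\varphi'^2-\frac\omega2\varphi^2)$. This is negative on a logarithmic cutoff of $1$, since $g$ vanishes linearly at both ends. So there is at most one hump, and $u=o(\kappa)$ outside it.

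By (c), from any point where $u$ is small compared with $\kappa$, we can double $u$ by moving a distance at most $Cu/\sqrt\kappa$ along $\G_N$. Repeating this, we see that a hump exists and that every point of $\G_N$ lies within arclength $o(\sqrt\kappa)$ of it. Thus $\G_N$ is one arc of length $(4+o(1))\sqrt\kappa$. It is short, so its endpoints are distinct. Moreover $cm=\int_{\G_N}u=(\frac83+o(1))\kappa^{3/2}$, which proves (ii).

Finally, suppose that a point $z$ has a profile of type (c) with $I<0$. On the subarc between $z$ and the nearer endpoint we have $u=o(\kappa)$, and $u$ attains there an interior maximum much larger than $u(z)$. The profile at this maximum is of type (c) and has a local maximum, which is impossible. So $I=0$ in case (c), as required.
\end{proof}

The set $\G_D$ is now a closed arc. Let $z\in\G_D$ be close to an endpoint, at distance $r$ from it, or else let $r$ be a small fixed radius. By Proposition \ref{arc} and the flatness of $K$, the disc $B_{r/C}(z)$ does not meet $\G_N$. Lemma \ref{bern} and the boundary H\"older estimate of \cite{jk} give $|p|\le C(d/r)^\alpha$ in a smaller disc, where $d={\rm dist}(\cdot,K)$. Interior estimates then give
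$$|D^2u|\le C(|\nabla p|+u)\le Cd^{\alpha-1}r^{-\alpha}.$$
So $u\in C^{1,\alpha}$ up to $\G_D$, with $q=1$ there, and $\G_D$ is $C^{1,\alpha}$. The hodograph method \cite{kn,ac} shows that $\G_D$ is analytic, with uniform estimates at the scale $r$.

\medskip\noindent{\it Symmetry.} We first note that $\psi>0$ in $\O$. Near $K$ this follows from \eqref{blow} and \eqref{airy}, since the rescalings of $\psi$ tend to $ay+y^2/2$, in $C^1$ up to the boundary if $a>0$. Away from $K$, the function $\psi$ tends to a radial function that vanishes on $\partial B_1$ and satisfies $\psi'/r=\frac12(1-j^2U^2-U'^2)<0$.

Rotating an area-bisecting line, we find one for which each open half-plane carries at most half of $T(u)$. The two even reflections $u_\pm$ have $V(u_\pm)=\pi$ and $T(u_\pm)\le T(u)$. Their values of $E$ and $N$ average to those of $u$. So both are solutions, and $T(u_\pm)=T(u)$. The function $u_+$ shares a piece of $\G_D$ with $u$, so it has the same normalization. It therefore has the same Airy function on its half-plane.

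The line passes close to the origin, where all these functions are analytic. Hence $\psi$ coincides with its mirror image $\psi'$ near the origin. Let $\O'$ be the mirror image of $\O$. Then $\psi=\psi'$ on the component of $\O\cap\O'$ that contains the origin. Both functions are positive in their own domain and vanish on its boundary, so this component equals both $\O$ and $\O'$. This completes the proof of (i).

\section{The spirals}\label{sspiral}

We now prove (iii). Fix a small $m$ and put the origin at an endpoint of $\G_N$. After a reflection, $\G_N$ leaves the origin with $\O$ on its left. Near the origin $u_s=(1+o(1))\sqrt\kappa$ on $\G_N$, and both arcs satisfy smooth estimates at the scale $|z|$. So $u(r\,\cdot)/r$ converges along subsequences as $r\to0$, smoothly up to the boundary away from $0$.

The limit, still denoted by $u$, is Lipschitz and harmonic in a domain bounded by two arcs from $0$ to $\infty$. It satisfies \eqref{bc} and \eqref{pnu} with $\lambda=0$, as well as the bound on $S$ in \eqref{S}. Moreover $\theta=(1+o(1))\sqrt\kappa$ on the whole of $\G_N$. It suffices to show that $u$ is a rotation of $u_*$.

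Let $w$ be the holomorphic function with ${\rm Im}\,w=u$ and $w(0)=0$. Along the oriented boundary, $dw/ds=1$ on $\G_D$ and $dw/ds=c+iu_s$ on $\G_N$. So $w$ maps the boundary homeomorphically onto a Lipschitz graph. The graph consists of the negative real axis and a curve with slope angle $\theta$. The map $w$ is proper, since it is Lipschitz, $|w|\ge|z|$ on the boundary, and $u\ge{\rm dist}(\cdot,K)/C$. By the argument principle it is a conformal bijection onto the epigraph.

Parametrize the epigraph conformally by the strip $0<{\rm Im}\,\zeta<\pi$. Let the real axis, with coordinate $\xi$, correspond to $\G_N$, and let $-\infty$ correspond to the origin. For a bounded function $f(\xi)$, let $\mathcal Nf$ be the outer normal derivative on $\R$ of its bounded harmonic extension that vanishes on the upper side. The operator $\mathcal N$ has symbol $k\coth\pi k$, and $\mathcal N1=1/\pi$. It is bounded from $H^1_{ul}$ to $L^2_{ul}$, where these norms are the suprema of the $H^1$ and $L^2$ norms over unit intervals.

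The bounded harmonic function $\arg(dw/d\zeta)-{\rm Im}\,\zeta$ equals $\theta$ on the lower side and $0$ on the upper side. The function $p$ equals $\log(c/\cos\theta)$ on the lower side and $0$ on the upper side. Put
$$\mu=\frac{u_\xi}u\;,\qquad\Lambda(\theta)=\frac12\Big(\tan\theta-\frac\kappa{c^2}\cot\theta\Big).$$
The curvature equation reads $Hs_\xi=-\mu\Lambda(\theta)$. So \eqref{pnu} and the Cauchy--Riemann equations give
\be\label{system}
\theta_\xi+\mu\,\Lambda(\theta)=\mathcal N\log\frac c{\cos\theta}\;,\qquad\partial_\xi\log\Big|\frac{dw}{d\zeta}\Big|=1-\mathcal N\theta,\qquad u_\xi=\Big|\frac{dw}{d\zeta}\Big|\sin\theta.
\ee

For $\theta=(1+o(1))\sqrt\kappa$ we have $\Lambda'=1+o(1)$, and $\Lambda$ vanishes at an angle in this range. Therefore \eqref{pitch} has a unique solution $\theta_0$ in the range, and $\beta=\Lambda(\theta_0)=(1+o(1))\kappa/\pi$. The constants $\theta_0$ and $\mu_0=1-\theta_0/\pi$ solve the first equation of \eqref{system}.

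Let $f=\theta-\theta_0$ and $\|f\|=\|f\|_{H^1_{ul}}$. By \eqref{S}, the graph is $C^{1,1/2}$-close to the real axis in every dyadic annulus, after rescaling. The Kellogg--Warschawski theorem \cite{po} then gives $\mu=1+o(1)$ and $\|f\|\le C\sqrt\kappa$. The last two equations of \eqref{system} imply
$$\frac1{\mu(\xi)}=\int_{-\infty}^\xi\frac{\sin\theta(\xi')}{\sin\theta(\xi)}\exp\Big(-\mu_0(\xi-\xi')+\int_{\xi'}^\xi\mathcal Nf\Big)\,d\xi'.$$
Since $|\int_{\xi'}^\xi\mathcal Nf|\le C\|f\|(1+\xi-\xi')$, it follows that $|\mu-\mu_0|\le C\|f\|/\sqrt\kappa$. Subtracting the constant solution from \eqref{system}, we get
$$f_\xi+\mu\big(\Lambda(\theta)-\Lambda(\theta_0)\big)=-\beta(\mu-\mu_0)+\mathcal N\log\frac{\cos\theta_0}{\cos\theta}\;.$$
The left-hand side is $f_\xi+k(\xi)f$ with $1/2\le k\le2$. The right-hand side has $L^2_{ul}$ norm at most $C\sqrt\kappa\,\|f\|$. As $f$ is bounded, integration from $-\infty$ gives $\|f\|\le C\sqrt\kappa\,\|f\|$. Hence $f=0$ for small $m$.

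The epigraph is therefore the sector $\theta_0<\arg w<\pi$. On it
$$\log|dw/dz|=p=\beta(\pi-\arg w),$$
so that $dz/dw=e^{i\alpha-\pi\beta}w^{-i\beta}$ for some real $\alpha$. This is a rotation of \eqref{spiral}.

On the two boundary arcs of $u_*$ we have $d\arg z/d\log|z|=-\beta$, and $sH=-\beta$ on $\G_N$ and $sH=\beta$ on $\G_D$. The convergence is smooth in annuli, so these relations hold in the limit $z\to0$ for the original solution. In particular $\arg z\to+\infty$ along both arcs, and by continuity in $r$ every rotation of $u_*$ occurs as a limit. Theorem \ref{main} is proved.\qed

\section{Further remarks}

The relaxation does not change the value of the problem for $m<m_1$. Remove from $\O$ two discs of small radius $r$ centred at $P_1$ and $P_2$. By (iii) their boundaries cross $\partial\O$ transversally, so what remains is a Lipschitz domain. The restriction of $u$ to it has Rayleigh quotient $\lambda+O(r^2)$. Thus \eqref{relax} equals the infimum of \eqref{shape} over Lipschitz domains, and Theorem \ref{main} describes the shapes that realize it.

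The theorem also suggests why the computations of \cite{bb} show convex shapes. For the limiting spiral, one full turn shrinks the distance to the centre by the factor $e^{-2\pi/\beta}$. Since $\beta$ is of order $m^{2/3}$, this is far below the size of any mesh.

Our constant $m_1$ is not explicit, and the proof does not cover the whole range $m<m_0$ in which the symmetry of the disc is broken. The smallness of $m$ is used in the flatness theory of Section \ref{sfree}, in the reduction to \eqref{ode}, and in the final contraction. It would be interesting to know whether the spirals persist for as long as part of the optimal boundary stays bare. We also do not know whether the optimal shape is unique up to rigid motions.

\begin{thebibliography}{99}\small
\bibitem{ab} E. Acerbi, G. Buttazzo: {\it Reinforcement problems in the calculus of variations.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986).
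\bibitem{ak} M. Allen, D. Kriventsov: {\it A spiral interface with positive Alt--Caffarelli--Friedman limit at the origin.} arXiv:1801.01940.
\bibitem{ac} H.W. Alt, L.A. Caffarelli: {\it Existence and regularity for a minimum problem with free boundary.} J. Reine Angew. Math. 325 (1981).
\bibitem{afp} L. Ambrosio, N. Fusco, D. Pallara: {\it Functions of Bounded Variation and Free Discontinuity Problems.} Oxford University Press, 2000.
\bibitem{bb} S. Bartels, G. Buttazzo: {\it Numerical solution of a nonlinear eigenvalue problem arising in optimal insulation.} arXiv:1708.03762.
\bibitem{bkw} S. Bartels, H. Keller, G. Wachsmuth: {\it Numerical approximation of optimal convex and rotationally symmetric shapes for an eigenvalue problem arising in optimal insulation.} Comput. Math. Appl. 119 (2022).
\bibitem{bcf} H. Brezis, L.A. Caffarelli, A. Friedman: {\it Reinforcement problems for elliptic equations and variational inequalities.} Ann. Mat. Pura Appl. 123 (1980).
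\bibitem{bbn} D. Bucur, G. Buttazzo, C. Nitsch: {\it Symmetry breaking for a problem in optimal insulation.} J. Math. Pures Appl. 107 (2017).
\bibitem{bbn2} D. Bucur, G. Buttazzo, C. Nitsch: {\it Two optimization problems in thermal insulation.} Notices Amer. Math. Soc. 64 (2017).
\bibitem{bg} D. Bucur, A. Giacomini: {\it A variational approach to the isoperimetric inequality for the Robin eigenvalue problem.} Arch. Ration. Mech. Anal. 198 (2010).
\bibitem{ck} L.A. Caffarelli, D. Kriventsov: {\it A free boundary problem related to thermal insulation.} Comm. Partial Differential Equations 41 (2016).
\bibitem{dcl} E. De Giorgi, M. Carriero, A. Leaci: {\it Existence theorem for a minimum problem with free discontinuity set.} Arch. Ration. Mech. Anal. 108 (1989).
\bibitem{dnst} F. Della Pietra, C. Nitsch, R. Scala, C. Trombetti: {\it An optimization problem in thermal insulation with Robin boundary conditions.} Comm. Partial Differential Equations 46 (2021).
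\bibitem{dlw} H. Du, Q. Li, C. Wang: {\it Compactness of $M$-uniform domains and optimal thermal insulation problems.} arXiv:2008.11144.
\bibitem{fj} N. Fusco, V. Julin: {\it A strong form of the quantitative isoperimetric inequality.} Calc. Var. Partial Differential Equations 50 (2014).
\bibitem{hll} Y. Huang, Q. Li, Q. Li: {\it Stability analysis on the thermal insulation problems.} arXiv:2011.00291.
\bibitem{jk} D. Jerison, C. Kenig: {\it Boundary behavior of harmonic functions in non-tangentially accessible domains.} Adv. Math. 46 (1982).
\bibitem{kt} C. Kenig, T. Toro: {\it Harmonic measure on locally flat domains.} Duke Math. J. 87 (1997).
\bibitem{kn} D. Kinderlehrer, L. Nirenberg: {\it Regularity in free boundary problems.} Ann. Scuola Norm. Sup. Pisa 4 (1977).
\bibitem{kr} D. Kriventsov: {\it A free boundary problem related to thermal insulation: flat implies smooth.} Calc. Var. Partial Differential Equations 58 (2019).
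\bibitem{ly} Q. Li, H. Yang: {\it Rigidity of stationary domains for Robin torsion in the plane.} arXiv:2611.21050.
\bibitem{po} Ch. Pommerenke: {\it Boundary Behaviour of Conformal Maps.} Springer, 1992.
\bibitem{re} E.R. Reifenberg: {\it Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type.} Acta Math. 104 (1960).
\bibitem{tvz} S. Terracini, G. Verzini, A. Zilio: {\it Spiraling asymptotic profiles of competition-diffusion systems.} Comm. Pure Appl. Math. 72 (2019).
\end{thebibliography}

\end{document}
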